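\documentclass[a4paper,abstracton]{scrartcl}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[inline]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{qst}[thm]{Question}
\newtheorem{clm}{Claim}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{On Borel colourings which break all symmetries of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tucker conjectured, and Babai proved, that two colours suffice to break all automorphisms of a connected, locally finite graph with infinite motion. We show that for graphs of bounded degree such a colouring can be found in a Borel way. More precisely, for every $\Delta$ there is $m$ such that every Borel graph with maximum degree $\Delta$ and motion at least $m$ has a Borel vertex colouring with two colours which is distinguishing on every component. The same holds for edge colourings.

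With no assumption on the motion, there is a Borel $2$-colouring whose automorphisms move every vertex only a bounded distance. The proofs do not use the classification of finite simple groups.
\end{abstract}

\section{Introduction}

A colouring of a graph is \emph{distinguishing} if the identity is the only automorphism preserving it \cite{albertsoncollins,babai-trees}. The \emph{motion} of a graph is the least number of vertices moved by a non-identity automorphism. Much of the work on distinguishing colourings of infinite graphs was driven by Tucker's Infinite Motion Conjecture \cite{tucker}. Its analogue for edge colourings was proved by Lehner \cite{lehner-edge}, and Lehner and Smith \cite{lehnersmith} made precise the sense in which edge colourings are easier to find than vertex colourings. For graphs of maximum degree $\Delta$, elementary methods gave vertex colourings with $O(\sqrt\Delta\log\Delta)$ colours \cite{lps}. The conjecture was finally settled with the help of the classification of finite simple groups.

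\begin{thm}[Babai \cite{babai}]
\label{thm:babai}
Every connected, locally finite graph with infinite motion has a distinguishing $2$-vertex colouring.
\end{thm}

The proof of Theorem~\ref{thm:babai} picks a root and assigns different tasks to different spheres around it. It is natural to ask whether the symmetries can also be broken by one rule, applied everywhere at once and without a root. Borel graphs are the standard setting for such questions, see \cite{kst,pikhurko}. A Borel graph typically has uncountably many components, and no Borel choice of a root in each of them.

For the translations of a group the answer is known. Seward and Tucker-Drob \cite{std}, building on Gao, Jackson and Seward \cite{gjs}, showed that every free Borel action of a countably infinite group admits a Borel $2$-colouring which breaks all translations of every orbit. Translations move every point, however, whereas a general automorphism may be supported on a very thin set. Here the usual strategy of reserving disjoint sets of vertices for different tasks meets a real obstruction. Marks \cite{marks} found a free Borel action of the free group $\langle a,b\rangle$ for which no Borel set meets every $a$-line while its complement meets every $b$-line.

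Our main result is that the answer is nevertheless positive for all graphs of bounded degree. By the motion of a Borel graph we mean the least motion of its components.

\begin{thm}
\label{thm:main}
For every $\Delta\in\mathbb N$ there is $m\in\mathbb N$ with the following property. Every Borel graph with maximum degree at most $\Delta$ and motion at least $m$ has a Borel $2$-vertex colouring which is distinguishing on every component.
\end{thm}

In particular, Theorem~\ref{thm:babai} has a Borel version for graphs of bounded degree. No set of measure zero is discarded, and there is no hypothesis on growth or amenability. A single finite or countable graph is a Borel graph, so this case is included as well. We make no attempt to optimise $m$, and our method does not cover locally finite graphs of unbounded degree.

Bilge and Kaya \cite{bilgekaya} introduced a Borel distinguishing number, which was studied further by Chen and Zou \cite{chenzou}. Their colourings must also break the automorphisms which exchange components. For entropy reasons this can require arbitrarily many colours, even when all components are double rays. We only consider automorphisms of individual components.

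The first step towards Theorem~\ref{thm:main} needs no assumption on the motion.

\begin{thm}
\label{thm:coarse}
For every $\Delta\in\mathbb N$ there is $s\in\mathbb N$ with the following property. Every Borel graph with maximum degree at most $\Delta$ has a Borel $2$-vertex colouring such that every colour preserving automorphism $\gamma$ of a component satisfies $d(v,\gamma v)\le s$ for all vertices $v$ of that component.
\end{thm}

\'Alvarez L\'opez, Barral Lij\'o and Nozawa \cite{aln} asked which connected, locally finite graphs have a $2$-colouring whose automorphisms all have bounded displacement. They constructed such colourings for graphs of symmetric growth, and gave a counterexample of unbounded degree. Theorem~\ref{thm:coarse} answers their question for all graphs of bounded degree. We borrow from \cite{aln}, and from its precursor \cite{cil}, the ideas of recognising markers by monochromatic neighbourhoods and of storing information in counts.

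After the first step, the remaining automorphisms have orbits of bounded size. We colour these orbits greedily in finitely many rounds, each time attacking the socle of the group which is still left. The main new point is that this succeeds for \emph{any} sufficiently sparse schedule of rounds. Nothing has to be reserved for later tasks, and so the obstruction of Marks does not arise.

We finish with the corresponding results for edge colourings and for Cayley graphs.

\section{Preliminaries}

\subsection{Basic notions and notations}

Graphs are simple and undirected, and we assume $\Delta\ge 2$. Distances and diameters are always measured in the ambient graph $G=(V,E)$. We write $B(X,r)$ for the set of vertices at distance at most $r$ from a vertex or set $X$. If the maximum degree is at most $\Delta$, then a ball of radius $r-1$ has at most $\Delta^r$ vertices.

From now on, an \emph{automorphism} is an automorphism of one component $C$ of $G$. It \emph{preserves} $W\subseteq V$ if it maps $W\cap C$ onto itself. The \emph{support} of a permutation is the set of points which it moves. A component with no non-identity automorphism has infinite motion. If a group $L$ leaves a set $y$ invariant, then $L^y$ denotes the permutation group induced on $y$.

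\subsection{Borel graphs}

The graph $G$ is \emph{Borel} if $V$ is a standard Borel space and $E$ is a Borel set of pairs. We use the following standard facts about locally finite Borel graphs; see \cite{kst} and the survey \cite{pikhurko}.

\begin{enumerate}[label=(B\arabic*)]
\item \label{B:kst} There is a Borel maximal independent set. If the maximum degree is at most $k$, then there is a Borel proper colouring with $k+1$ colours.
\item \label{B:choice} The finite subsets of $V$ form a standard Borel space, and thus carry a Borel linear order. By the Lusin--Novikov theorem, quantifying over the vertices or finite subsets of a component preserves Borelness. In particular, we can make Borel choices among finitely many options, and we can apply \ref{B:kst} to auxiliary graphs whose vertices are finite subsets of $V$.
\item \label{B:extend} Fix finitely many Borel subsets of $V$. Then it is a Borel condition that a bijection between two non-empty finite subsets of a component extends to an automorphism preserving these sets.
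\end{enumerate}

To see \ref{B:extend}, note that by K\H onig's lemma such an extension exists if and only if, for every $r$, the bijection extends to an isomorphism between the $r$-neighbourhoods of its domain and its range which respects the given sets.

\subsection{Aperiodic colourings}

We need a version of the theorem of Seward and Tucker-Drob in which the group acting freely may vary from orbit to orbit. We can afford four colours, which makes the proof short. It follows the marker method of \cite{gjs,std}.

\begin{lem}
\label{lem:aperiodic}
Let a countable group $\Lambda$ act in a Borel way, on the right, on a standard Borel space $X$. Assume that points in the same orbit have the same stabiliser. Then there is a Borel map $b\colon X\to\{0,1,2,3\}$ such that for any distinct points $x,x'$ in the same orbit there is $w\in\Lambda$ with $b(xw)\ne b(x'w)$.
\end{lem}

\begin{proof}
On a finite orbit, give colour $1$ to the least point and colour $0$ to all others. Now let $O$ be an infinite orbit. Its common stabiliser $N$ is normal, and the infinite group $\Gamma=\Lambda/N$ acts freely and transitively on $O$. A fixed enumeration of $\Lambda$ induces enumerations of $\Gamma$ and of its finite subsets. Whenever we pick an element or a finite subset of $\Gamma$ we take the first suitable one, so these choices depend only on $N$, and in a Borel way. All other choices are applications of \ref{B:kst} and \ref{B:choice}, made separately on the countably many Borel sets on which the sizes of the chosen subsets of $\Gamma$ are constant.

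We construct sets $O=D_1\supseteq D_2\supseteq\cdots$ and finite symmetric sets $T_n\subseteq \Gamma$ containing $1$, such that $xT_n$ meets $D_n$ for every $x\in O$. We start with $T_1=\{1\}$. Stage $n$ colours $D_n\setminus D_{n+1}$, and points lying in every $D_n$ receive colour $0$.

At stage $n$, write $T=T_n$, pick $g\notin T$, and let $J=T\cup gT\cup Tg^{-1}$. Then every set $xJ$ contains a point of $D_n$ other than $x$. Let $F'$ be a finite symmetric set containing $J$ and the first $n$ elements of $\Gamma$, and put $F=TF'T$. For every $x$ we have
\[
|xF\cap D_n|\ge |F'|/|T|\ge |F|/|T|^3 .
\]
Hence, if $F'$ is large enough, every set $x(F\setminus J^2)$ contains at least $\ell+1$ points of $D_n$, where $\ell=\lceil 11\log_2|F|\rceil$.

Let $M\subseteq D_n$ be maximal such that the sets $zF^2$, $z\in M$, are pairwise disjoint. Then $xF^5$ meets $M$ for every $x\in O$. By \ref{B:kst} we can label the points of $M$ by binary words of length $\ell$ such that distinct $z,z'\in M$ with $z'\in zF^{11}$ have different labels. For each $z\in M$ do the following.
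\begin{itemize}
\item Give colour $2$ to $z$, and colour $3$ to one other point of $D_n\cap zJ$.
\item List the points of $D_n\cap z(F\setminus J^2)$ according to the enumeration of $\Gamma$. Call the first one $z^*$, and write the label of $z$ on the next $\ell$ points, using the colours $0$ and $1$.
\end{itemize}
Put $D_{n+1}=\{z^*\mid z\in M\}$ and $T_{n+1}=F^6$, and give colour $0$ to all remaining points of $D_n\setminus D_{n+1}$.

Whatever colours are used later on $D_{n+1}$, we have
\[
M=\{x\in D_n\mid b(x)=2 \text{ and some point of $D_n\cap xJ$ has colour $3$}\}.
\]
Indeed, a point of $D_n\setminus M$ with colour $2$ has the form $z^*$. The set $z^*J$ lies in $zF^2$ and misses $zJ$. Thus it contains no point coloured $3$ at stage $n$, and no point of $D_{n+1}$ except $z^*$ itself.

Suppose now that $x'=xg$ with $g\ne1$, and that $b(xw)=b(x'w)$ for all $w\in\Gamma$. The map $\varphi\colon xw\mapsto x'w$ is a permutation of $O$ which commutes with the action and preserves $b$. By the description of $M$ and induction on $n$, it preserves $D_n$, the set $M$ of stage $n$, the labels, and $D_{n+1}$. Take a stage at which $g\in F$, and $w\in F^5$ with $z=xw\in M$. Then $\varphi(z)=zw^{-1}gw$ is a point of $M\cap zF^{11}$ which differs from $z$ but has the same label. This is a contradiction.
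\end{proof}

\section{Proof of the main results}

The first two subsections are about permutation groups and describe the greedy procedure. The third proves Theorem~\ref{thm:coarse}, and the fourth combines the two parts.

\subsection{Colouring one cell}

Let $Q$ be a permutation group on a finite set $Y$. Its socle, that is, the product of its minimal normal subgroups, has the form
\[
S=Z\times T_1\times\cdots\times T_k,
\]
where $Z$ is the product of the abelian minimal normal subgroups and the $T_i$ are non-abelian simple groups. Let $\pi_i\colon S\to T_i$ be the projections. We call $A\subseteq Y$ \emph{good} for $Q$ if its setwise stabiliser $S_A$ in $S$ satisfies
\[
S_A\cap Z=1\qquad\text{and}\qquad \pi_i(S_A)\ne T_i\quad\text{for all $i$.}
\]

The next lemma plays a role similar to that of Babai's theorem on simple quotients in \cite{babai}. It is much easier, because it only concerns the socle.

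\begin{lem}
\label{lem:good}
Every finite permutation group has a good set.
\end{lem}

\begin{proof}
For each orbit $\Omega$ of $S$ we find $A\subseteq\Omega$ such that $S_A\cap Z$ acts trivially on $\Omega$, and $\pi_i(S_A)\neq T_i$ whenever $T_i$ acts non-trivially on $\Omega$. The union of these sets is then good.

Fix $x\in\Omega$ and let $P=S_x$. Let $I$ be the set of those $i$ for which $T_i$ acts non-trivially on $\Omega$ and $\pi_i(P)=T_i$. If $I=\emptyset$, then $A=\{x\}$ works, since an element of the central subgroup $Z$ which fixes $x$ fixes all of $\Omega$. So assume that $I\ne\emptyset$.

For $i\in I$ the group $P\cap T_i$ is normal in $T_i$. It is not all of $T_i$, because $T_i$ is normal in $S$ and acts non-trivially on $\Omega$. Hence $P\cap T_i=1$. Write $T_J=\prod_{j\in J}T_j$, and choose $J\subseteq I$ maximal such that $P\cap T_J=1$. Then $J\ne\emptyset$. Pick $t\in T_J$ with $\pi_j(t)\ne1$ for all $j\in J$, and put
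\[
A=\{x,tx\},\qquad P'=P\cap S_{tx}.
\]
For $g\in P'$ we have $g^{-1}t^{-1}gt\in P\cap T_J=1$. Thus $P'$ centralises $t$, and so $\pi_j(P')\ne T_j$ for all $j\in J$.

Next let $i\in I\setminus J$. The group $H=P\cap T_{J\cup\{i\}}$ is non-trivial and normal in $P$, and $\pi_i$ is injective on it. Hence $\pi_i$ maps $H$ isomorphically onto $T_i$. Since $P\cap T_i=1$, there is $j\in J$ with $\pi_j(H)\ne1$, and then $\pi_j$ maps $H$ isomorphically onto $T_j$. It follows that the restrictions of $\pi_i$ and $\pi_j$ to $P$ have the same kernel, namely the centraliser of $H$ in $P$. As $\pi_j(P')\ne\pi_j(P)$, we get $\pi_i(P')\ne T_i$.

We have shown that $\pi_i(P')\neq T_i$ for every $T_i$ acting non-trivially on $\Omega$. The same holds for $S_A$, because $P'$ has index at most $2$ in $S_A$. Finally, let $z\in S_A\cap Z$. If $zx=tx$, then $P$ fixes $tx$ because $z$ is central. This gives $P'=P$, contradicting $\pi_j(P')\ne T_j$ for $j\in J$. So $z$ fixes $x$, and hence all of $\Omega$.
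\end{proof}

\subsection{Colouring in rounds}

Consider a countable set which is partitioned into \emph{cells} of size at most $q$. Let $L$ be a closed subgroup of the compact group $\prod_y\Sym(y)$, where $y$ runs over the cells. Assume that each cell is assigned a \emph{round} in $\{0,1,\dots,r\}$. The cells of round $0$ are not available for colouring.

The \emph{greedy procedure} starts with $L_1=L$. For $t=1,\dots,r$ it picks, in each cell $y$ of round $t$, an arbitrary set $A_y\subseteq y$ which is good for $L_t^y$. It then puts
\[
L_{t+1}=\{g\in L_t\mid gA_y=A_y\text{ for all cells $y$ of round $t$}\}.
\]
Let $\lambda=\lfloor\log_2 q!\rfloor$, so that a chain of subgroups of $\Sym(y)$ has at most $\lambda$ strict inclusions, and let
\[
h(q)=(\lambda+1)^2 .
\]
It is essential that $h(q)$ does not depend on the number $r$ of rounds.

\begin{prp}
\label{prp:greedy}
Assume that no non-identity element of $L$ is supported on the cells of round $0$ and of at most $h(q)$ further rounds. Then $L_{r+1}=1$.
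\end{prp}

\begin{proof}
Write $h=h(q)$ and suppose that $L_{r+1}\ne1$. We go back through the rounds and construct numbers $r+1=t_0>t_1>\dots>t_{h+1}\ge1$ and groups $N_0,\dots,N_{h+1}$ such that
\begin{enumerate}[label=(\alph*)]
\item \label{inv:normal} $N_j$ is a non-trivial closed normal subgroup of $L_{t_j}$, and
\item \label{inv:support} $N_j$ acts trivially on every cell whose round is at least $t_j$ and is not among $t_1,\dots,t_j$.
\end{enumerate}
We start with $N_0=L_{r+1}$.

Let $j\le h$ and assume that $N_j$ has been constructed. By \ref{inv:support} and the hypothesis, $N_j$ acts non-trivially on a cell whose round $t$ satisfies $1\le t<t_j$. Choose such a cell $y$ with $t$ as large as possible, and put $t_{j+1}=t$. Since $N_j\le L_{t+1}$, the group $N_j^y$ stabilises $A_y$.

Let $M$ be the smallest closed normal subgroup of $L_t$ containing $N_j$. For every cell $x$, the group $M^x$ is the normal closure of $N_j^x$ in $L_t^x$. In particular, $M$ and $N_j$ act non-trivially on the same cells. Call $x$ \emph{stable at step $j$} if $M^x=N_j^x$.

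Let $\mathcal D$ be the family of all subgroups of $M$ obtained as follows: take a stable cell $x$, take a subgroup which is maximal among the proper subgroups of $M^x$ that are normal in $L_t^x$, and form its preimage in $M$. Every $D\in\mathcal D$ is open in $M$ and normal in $L_t$. Moreover, $M/D$ is a minimal normal subgroup of $L_t/D$, and stability gives
\begin{equation}
\label{eq:cover}
N_jD=M .
\end{equation}
Let $N_{j+1}$ be the intersection of $M$ and all members of $\mathcal D$. This is a closed normal subgroup of $L_t$, and it satisfies \ref{inv:support} by the choice of $t$.

\begin{clm}
The group $N_{j+1}$ is non-trivial.
\end{clm}

Suppose not. The kernel of $M$ on $y$ is an open proper subgroup of $M$. By compactness it contains a finite intersection $D^*=D_1\cap\dots\cap D_p$ of members of $\mathcal D$, and we may assume that no $D_i$ contains the intersection of the others. Then $(D_1\cap\dots\cap D_{i-1})D_i=M$ for each $i$, so the natural map $M/D^*\to\prod_i M/D_i$ is an isomorphism which respects the action of $L_t$. Hence $M/D^*$ is a product of minimal normal subgroups of $L_t/D^*$. Its image $M^y$ is therefore a product of minimal normal subgroups of $L_t^y$.

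The non-trivial group $N_j^y\le M^y$ stabilises the good set $A_y$. So these minimal normal subgroups cannot all be abelian. Let $F$ be a non-abelian one. It is a direct factor of the socle of $L_t^y$, and projecting onto it gives an epimorphism $M\to F$. Its kernel $K$ contains $D^*$, and is maximal among the proper subgroups of $M$ that are normal in $L_t$.

If no $D_i$ were contained in $K$, then every $D_i$ would map onto $F$. As $F$ is perfect, the iterated commutator $[D_1,\dots,D_p]$ would map onto $F$ as well. This is impossible, because that commutator lies in $D^*\le K$. Hence $D_i\le K$ for some $i$, and \eqref{eq:cover} gives $N_jK=M$. So $N_j^y$ projects onto $F$, and thus onto a non-abelian simple factor of the socle. This contradicts the goodness of $A_y$ and proves the claim.

\medskip

The construction is now complete. Let $x$ be a cell on which $N_{h+1}$ acts non-trivially. Then every $N_j$ acts non-trivially on $x$. Consider the steps $j=0,\dots,h$.

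If $x$ is not stable at step $j$, then $N_j^x$ is normal in $L_{t_j}^x$ but not in $L_{t_{j+1}}^x$. The chain
\[
L_{t_0}^x\le L_{t_1}^x\le\dots\le L_{t_{h+1}}^x
\]
therefore increases strictly at that step, and this happens at most $\lambda$ times. If $x$ is stable at step $j$, then $N_{j+1}^x$ is a proper subgroup of $N_j^x$. This happens at most $\lambda$ times in succession. So there are at most $\lambda+\lambda(\lambda+1)<h+1$ steps, a contradiction.
\end{proof}

\subsection{Making the orbits bounded}

We prove Theorem~\ref{thm:coarse} in a form which leaves room for the greedy procedure. Fix the absolute constants
\[
r_i=2^i-1\quad(1\le i\le12),\qquad \rho=r_{12},\qquad a=2\rho+4 .
\]

\begin{prp}
\label{prp:markers}
For every $\Delta$ there is $s\ge2\rho+2$ with the following property. Let $G$ be a Borel graph with maximum degree at most $\Delta$ whose components all have more than $s$ vertices. Then there is a Borel set $W\subseteq V$ such that
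\begin{enumerate}[label=(\roman*)]
\item \label{itm:balls} $W$ is a union of balls with radii between $1$ and $\rho$, any two of which are at distance at least $4$, and
\item \label{itm:orbits} in each component, every orbit of the group of automorphisms preserving $W$ has diameter at most $s$.
\end{enumerate}
\end{prp}

Theorem~\ref{thm:coarse} follows by using $W$ as a colour class. On components with at most $s$ vertices any colouring will do.

\begin{proof}
Let $n$ be a large integer, which will be chosen in terms of $\Delta$. Implied constants depend only on $\Delta$. We shall take $s\ge n\Delta^a$. In particular, for every vertex there is a vertex at distance $\rho$ from it.

\medskip\noindent\emph{Clusters.}
Let $P\subseteq V$ be a maximal Borel set of vertices at pairwise distance at least $a$. Every vertex $v$ is at distance less than $a$ from some point $p(v)\in P$. Let $H$ be the graph on $P$ in which distinct points are adjacent if their distance is less than $2a$. If $u$ and $v$ are adjacent in $G$, then $p(u)$ and $p(v)$ are equal or adjacent in $H$.

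Choose a maximal Borel family $\mathcal K$ of $H$-connected $(n+1)$-element subsets of $P$ at pairwise distance at least $4a$. Call its members \emph{clusters}, and let $P_0$ be their union. In each cluster choose a \emph{spare} point whose removal leaves the cluster $H$-connected. The other $n$ points are \emph{ordinary}.

A \emph{pocket} is a component of the subgraph of $G$ induced by $\{v\mid d(v,P_0)>5a\}$. As $v$ runs over a pocket, the points $p(v)$ form an $H$-connected set at distance more than $4a$ from $P_0$. By the maximality of $\mathcal K$, this set has at most $n$ elements. Hence every pocket has at most $n\Delta^a$ vertices. It follows that every component of $G$ contains a cluster.

\medskip\noindent\emph{Labels.}
For a cluster $K$, let $R^+(K)$ be the union of $B(K,8a)$ and all pockets meeting this set. Then $|R^+(K)|=O(n^2)$, and each vertex lies in $R^+(K)$ for only $O(n)$ clusters $K$. The intersection graph of the sets $R^+(K)$ thus has maximum degree $O(n^3)$, and its square has maximum degree $O(n^6)$.

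A \emph{label} is a vector of eight non-negative integers with sum $n$. There are $\binom{n+7}{7}\ge n^7/7!$ labels. So we can fix $n$ such that, by \ref{B:kst}, there is a Borel assignment of labels to clusters which is a proper colouring of that square. We then fix $s\ge\max(n\Delta^a,2\rho+2)$ large enough that $|R^+(K)|\le s$ for all $K$.

A \emph{blob of type $i$} is a ball $B(p,r_i)$ with $p\in P_0$. If $K$ has label $(n_1,\dots,n_8)$, put one blob around each ordinary point of $K$, in such a way that exactly $n_i$ of them have type $i$. Let $W_K$ be the union of these blobs, and let $W_0=\bigcup_K W_K$. Later we shall add one blob of type $9$, $10$, $11$ or $12$ around each spare point, and $W$ will be the union of all blobs.

Blobs with different centres are at distance at least $a-2\rho=4$. This gives \ref{itm:balls}, and shows that the blobs are the components of $G[W]$. The diameter of a blob of type $i$ lies between $r_i$ and $2r_i<r_{i+1}$, so it determines the type. Blobs whose centres are adjacent in $H$ are at distance less than $2a$, while blobs from different clusters are at distance at least $4a-2\rho>2a$.

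Consequently, every automorphism $\gamma$ preserving $W_0$ permutes the sets $W_K$ in its component. We write $\gamma K$ for the cluster with $W_{\gamma K}=\gamma W_K$. The clusters $K$ and $\gamma K$ have the same label.

\begin{clm}
\label{clm:free}
If an automorphism preserving $W_0$ fixes one cluster, then it fixes all clusters in its component.
\end{clm}

Let $R(K)$ be the union of $B(W_K,7a+1)$ and all components of $G[\{v\mid d(v,W_0)>7a\}]$ which meet this set. Since $R(K)$ is defined in terms of $W_K$ and $W_0$ alone, we have $\gamma R(K)=R(\gamma K)$ whenever $\gamma$ preserves $W_0$. Every point of $P_0$ is within distance $2a$ of $W_0$, so each of these components lies in a pocket. Hence $R(K)\subseteq R^+(K)$. Moreover, $R(K)$ induces a connected subgraph, and therefore has diameter at most $s$.

Every edge of $G$ lies in some $R(K)$. This is clear if one of its ends is within distance $7a$ of $W_0$. Otherwise the edge lies in a component of $G[\{v\mid d(v,W_0)>7a\}]$, and this component contains a vertex at distance exactly $7a+1$ from $W_0$.

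Call distinct clusters $K,K'$ \emph{linked} if $R(K)\cap R(K')\ne\emptyset$. We have just seen that the clusters in a component of $G$ form a connected graph under this relation. The relation is invariant under automorphisms preserving $W_0$. By the choice of the labels, the clusters linked to a given cluster have pairwise different labels. So an automorphism which preserves $W_0$ and fixes $K$ also fixes every cluster linked to $K$. This proves the claim.

\medskip\noindent\emph{The spare blobs.}
Call clusters $K,K'$ \emph{equivalent} if $K'=\gamma K$ for some automorphism $\gamma$ preserving $W_0$. This relation is Borel by \ref{B:extend}. Let $w=(l_1,\dots,l_k)$ be a finite sequence of labels. There is at most one walk $K,K_1,\dots,K_k$ of successively linked clusters in which $K_i$ has label $l_i$. Put $Kw=K_k$ if this walk exists and $K_k$ is equivalent to $K$, and put $Kw=K$ otherwise.

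The Borel map $K\mapsto Kw$ commutes with all automorphisms preserving $W_0$. It is therefore surjective on each equivalence class, and by Claim~\ref{clm:free} it is also injective. These maps define a Borel right action on $\mathcal K$ of the free group $\Lambda$ generated by all finite sequences of labels. Its orbits are the equivalence classes. Equivalent clusters have the same stabiliser in $\Lambda$, because the action commutes with the automorphisms preserving $W_0$.

Let $b\colon\mathcal K\to\{0,1,2,3\}$ be given by Lemma~\ref{lem:aperiodic}, and put a blob of type $9+b(K)$ around the spare point of $K$. This completes the definition of $W$.

Let $\gamma$ preserve $W$. Then $\gamma$ preserves the types of blobs, and hence $W_0$. The spare blob of $K$ is the only spare blob at distance less than $2a$ from $W_K$, so $b(\gamma K)=b(K)$ for every cluster $K$ in the component. Thus
\[
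b((\gamma K)w)=b(\gamma(Kw))=b(Kw)\qquad\text{for all }w\in\Lambda,
\]
and the choice of $b$ gives $\gamma K=K$. So $\gamma$ preserves every set $R(K)$. These sets cover the component and have diameter at most $s$, which proves \ref{itm:orbits}.
\end{proof}

\subsection{Breaking the remaining automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be as in Proposition~\ref{prp:markers}, and put
\[
q=\Delta^{s+1},\qquad h=h(q),\qquad R=(2h+2)(s+1),\qquad m=\Delta^{R+s+1}+1 .
\]
Let $G$ have maximum degree at most $\Delta$ and motion at least $m$. A component with at most $s$ vertices has no non-identity automorphism and can be coloured blue. So we may assume that Proposition~\ref{prp:markers} applies to $G$. Let $W$ be the set it provides.

In each component, let $L$ be the group of automorphisms preserving $W$, and call its orbits \emph{cells}. Cells have diameter at most $s$, and thus size at most $q$. The group $L$ is a closed subgroup of the product of the symmetric groups on the cells. By \ref{B:extend}, the partition of $V$ into cells is Borel.

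\medskip\noindent\emph{Protecting $W$.}
The distance to $W$ is constant on each cell. Among the cells at distance at least $3$ from $W$, choose a maximal Borel family no two members of which are joined by an edge. Call its members \emph{guards}. Let $D$ be the union of $B(W,1)$ and all guards. Colour $W$ red and $D\setminus W$ blue.

The set $D$ is a union of cells. By \ref{itm:balls} and the choice of the guards, each component of $G[D]$ is either the $1$-neighbourhood of one of the balls forming $W$, or a subset of one guard. So each of these components has diameter at most $s$.

\begin{clm}
\label{clm:recognise}
However the vertices outside $D$ are coloured, every colour preserving automorphism preserves $W$.
\end{clm}

A vertex at distance $1$ from $W$ is blue, and a vertex at distance $2$ has a blue neighbour. Let $v$ be at distance at least $3$ from $W$. If its cell is not a guard, then by maximality it is joined to a guard by an edge. Since both cells are orbits of $L$, the vertex $v$ itself has a neighbour in that guard.

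Hence $B(v,1)$ contains a blue vertex for every $v\notin W$. If $v\in W$ and $B(v,1)$ is red, then $B(v,1)\subseteq W$. On the other hand, $W$ is a union of balls of radius $1$ by \ref{itm:balls}. So $W$ is precisely the union of all red balls of radius $1$, and the claim follows.

\medskip\noindent\emph{The rounds.}
Assign round $0$ to the cells in $D$. Join two of the other cells if their distance is at most $R$. The resulting Borel graph has bounded degree. By \ref{B:kst}, we can therefore assign rounds $1,\dots,r$ to these cells in a Borel way, such that distinct cells of the same round are at distance more than $R$.

\begin{clm}
\label{clm:sparse}
In each component, no non-identity element of $L$ is supported on the cells of round $0$ and of at most $h$ further rounds.
\end{clm}

Let $U$ be the union of $D$ and the cells of at most $h$ further rounds. Partition $U$ into \emph{blocks}, namely the components of $G[D]$ and the cells in $U\setminus D$. Every block has diameter at most $s$.

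Let $u$ and $v$ lie in the same component of $G[U]$. Take a shortest sequence of blocks leading from $u$ to $v$ in which consecutive blocks are joined by an edge. Its blocks are distinct, and no two consecutive ones lie in $D$. If there were at least $2h+2$ blocks, then the first $2h+2$ would include $h+1$ cells outside $D$. Two of these would have the same round and would be at distance at most $R$, which is impossible. So there are at most $2h+1$ blocks, and $d(u,v)\le R$.

Suppose now that $\gamma\in L$ is supported on $U$ and moves a vertex $v$. Since $U$ is a union of cells, $\gamma$ permutes the components of $G[U]$. Let $Y$ be the union of the images of the component containing $v$ under all powers of $\gamma$. Then $Y\subseteq B(v,R+s)$, so $|Y|<m$. Every neighbour of $Y$ outside $Y$ lies outside $U$, and is thus fixed by $\gamma$. Hence the permutation which agrees with $\gamma$ on $Y$ and fixes all other vertices is an automorphism. It moves $v$, but it moves fewer than $m$ vertices. This contradiction proves the claim.

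\medskip

Run the greedy procedure in all components simultaneously. In each cell $y$ of round $t\ge1$, let $A_y$ be the least set which is good for $L_t^y$; it exists by Lemma~\ref{lem:good}. The group $L_t$ consists of the automorphisms which preserve both $W$ and the union of the sets chosen before round $t$. By \ref{B:extend} and induction on $t$, the groups $L_t^y$ and the sets $A_y$ therefore depend on $y$ in a Borel way.

Colour $A_y$ red and $y\setminus A_y$ blue. We obtain a Borel $2$-colouring of $V$. By Claim~\ref{clm:recognise}, a colour preserving automorphism belongs to $L$. It then preserves every cell and every set $A_y$, so it belongs to $L_{r+1}$. By Claim~\ref{clm:sparse} and Proposition~\ref{prp:greedy}, this group is trivial.
\end{proof}

\section{Edge colourings and Cayley graphs}

We first deduce a Borel version, for bounded degree, of Lehner's theorem on edge colourings \cite{lehner-edge}. Write $m(\Delta)$ for the constant in Theorem~\ref{thm:main}.

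\begin{cor}
Every Borel graph with maximum degree at most $\Delta$ and motion at least $\max(5,2m(2\Delta))$ has a Borel $2$-edge colouring which is distinguishing on every component.
\end{cor}

\begin{proof}
Components with at most four vertices have no non-identity automorphism and can be ignored. For a connected graph with at least five vertices, the natural map from its automorphism group to that of its line graph is an isomorphism, by Whitney's theorem and its extension to infinite graphs \cite{jung}. In such a graph, every vertex moved by an automorphism lies on an edge moved by it. So the line graph of the remaining components is a Borel graph with maximum degree at most $2\Delta$ and motion at least $m(2\Delta)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

The theorem of Seward and Tucker-Drob provides equivariant Borel maps to the set of $2$-colourings of a group which are preserved by no non-trivial translation. When a Cayley graph has large motion, we can break all of its automorphisms in this way.

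\begin{cor}
Let $X$ be a Cayley graph of a finitely generated group $\Gamma$, with degree $\Delta$ and motion at least $m(\Delta)$. Then for every free Borel action of $\Gamma$ on a standard Borel space $\Omega$ there is an equivariant Borel map from $\Omega$ to the set of distinguishing $2$-vertex colourings of $X$.
\end{cor}

\begin{proof}
Let the edges of $X$ be the pairs $\{g,gu\}$, where $u$ runs over a symmetric generating set. Define a Borel graph on $\Omega$ by joining each $x$ to the points $u^{-1}x$. For every $x$, the map $g\mapsto g^{-1}x$ is an isomorphism from $X$ to the component of $x$. Let $c$ be the colouring given by Theorem~\ref{thm:main}, and map $x$ to the colouring $g\mapsto c(g^{-1}x)$.
\end{proof}

In particular, if $\Gamma$ is infinite, then a distinguishing $2$-colouring of such a Cayley graph can be obtained as a factor of any free probability measure preserving action of $\Gamma$, however small its entropy.

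Bounded degree is used twice in our proof. Theorem~\ref{thm:coarse} fails without it by the example in \cite{aln}, and the number $h(q)$ in Proposition~\ref{prp:greedy} grows with the size of the cells. We leave the remaining case open.

\begin{qst}
Does every locally finite Borel graph with infinite motion have a Borel $2$-vertex colouring which is distinguishing on every component?
\end{qst}

\end{document}
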